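\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\PP}{\mathbf P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\Hr}{\mathsf H}
\newcommand{\cc}{\mathsf c}
\newcommand{\Sev}{\mathsf{Sev}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Mb}{\overline M}
\newcommand{\lang}{\left\langle}
\newcommand{\rang}{\right\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{tm}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Completed cycles in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}

\subsubsection{}
The GW/H correspondence of Okounkov and Pandharipande \cite{OP1} concerns maps to a nonsingular curve. It replaces each descendent $\tau_k(\omega)$ of the point class by a universal combination of ramification conditions, the completed cycle. Ramification over a point is a special case of tangency to a divisor, so the same question can be asked for any target.

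We prove the correspondence for \emph{every} nonsingular complex projective variety $Y$, in all genera and all curve classes, with closed formulas for the completed cycles (Theorem \ref{T1}). These depend only on $N=\dim Y$. For $N=1$ they are the completed cycles of \cite{OP1}. For $N=2$ they are the integrals of the KdV equation, and for $N\ge3$ they are the integrals of its dispersionless limit.

\subsubsection{}
For surfaces, the auxiliary divisor can be removed from the statement. Each $\tau_k(\omega)$ equals an explicit polynomial in the conditions ``to have an $m$-fold point at an assigned position'' (Theorem \ref{T2}). The stationary theory of any surface is therefore equivalent to the count of curves with assigned multiple points.

For $N\geq 3$, we also go beyond the point class. Theorem \ref{T3} converts arbitrary products of descendents of even classes of codimension at least $2$ supported on the divisor. For $\PP^N$, these are the descendents of all linear subspaces of codimension at least $2$.

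The results have three limitations. Descendents of the identity, and of divisors when $N\ge 2$, are not treated. For $N\ge3$, the tangency numbers are virtual counts. For $N=4$, the condition that the remaining intersections with the divisor be free has correction terms in genus at least $3$, which we define but do not evaluate.

\subsubsection{}
That descendents and relative conditions are related by a triangular transformation is known from the work of Maulik and Pandharipande \cite{MP} and Hu, Li, and Ruan \cite{HLR}. Our starting point is the degeneration used in \cite{MP}.

Explicit results in dimension greater than $1$ have been confined to low genus. Gathmann \cite{Ga1} gave a recursion in genus $0$. Graber, Kock, and Pandharipande \cite{GKP} related first descendents to characteristic numbers, for $\PP^2$ up to genus $2$. McDuff and Siegel \cite{McS} defined local tangency invariants in genus $0$ and asked how they differ from descendents. Mikhalkin and Siegel \cite{MiS} answered this in genus $0$, and the genus $0$ coefficients of Theorem \ref{T1} appear in their work. The naive tangency conditions of Janda and Yu \cite{JY} exist in all genera, but they are polynomials in descendents and still contain the boundary terms computed here. We know of no earlier closed form of the correspondence in all genera for any $N\ge2$.

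The link between double ramification cycles and KdV is due to Buryak \cite{Bu}. Our treatment of blow-ups follows an idea of Gross, Pandharipande, and Siebert \cite{GPS}. Earlier blow-up formulas include those of Gathmann \cite{Ga2} in genus $0$ and Hu \cite{Hu} for multiplicities $0$ and $1$.

\subsection{Gromov-Witten theory}

Let $Y$ be nonsingular, projective, and connected, of dimension $N\geq 1$. Let $\omega$ be the class of a point, and let $\beta\in H_2(Y,\Z)$. We work with the disconnected series
$$
\lang \prod_{i=1}^n\tau_{k_i}(\alpha_i)\rang^Y_\beta
=\sum_{g\in\Z}\hbar^{g-1}\int_{[\Mb^\bullet_{g,n}(Y,\beta)]^{vir}}\prod_{i=1}^n\psi_i^{k_i}\ev_i^*(\alpha_i)\,.
$$
Connected components which are both contracted and unmarked are excluded throughout. The \emph{stationary sector} consists of the series with all $\alpha_i=\omega$.

\subsection{Hurwitz theory}

\subsubsection{}
A nonempty nonsingular divisor $\iota:D\hookrightarrow Y$ is \emph{admissible} for $\beta$ if it contains no curve $C$ for which $\beta-[C]$ is effective or zero. For $N\ge2$, we also require $D$ to be connected. On a curve, every nonempty finite set is admissible. In general, a generic hypersurface of large degree is admissible (Lemma \ref{adm}).

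For a partition $\mu$, we always write
$$
d=|\mu|\,,\qquad \ell=\ell(\mu)\,.
$$
Let $\gamma\in H^*(D,\Q)$ be even. The relative condition $T_\mu(\gamma)$ consists of $\ell$ ordered points of contact with $D$, of orders $\mu_1,\dots,\mu_\ell$, constrained by the class $\Delta_*\gamma$. Here $\Delta:D\to D^\ell$ is the small diagonal. We set $T_\emptyset(\gamma)=\int_D\gamma$, and
$$
(\mu,\gamma)=\frac{T_\mu(\gamma)}{|\Aut(\mu)|}\,,\qquad (\mu)_y=(\mu,[y])\quad\text{for }y\in D\,.
$$
For a product $F$ of such conditions, let $\lang F\rang^{Y/D}_\beta$ be the disconnected relative invariant with no interior markings, summed over the genus with weight $\hbar^{g-1}$. It vanishes unless the contact orders add up to $D\cdot\beta$. We extend the bracket linearly in $F$.

\subsubsection{}
The \emph{Hurwitz numbers} of $Y$ are obtained by imposing $F$ and leaving all other intersections with $D$ free:
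\begin{equation}\label{defH}
\Hr_\beta(F)=\lang F\,\exp\Omega\rang^{Y/D}_\beta\,,\qquad \Omega=T_{(1)}(1)\quad\text{if } N\neq4\,.
\end{equation}
A definition of $\Omega$ valid for all $N$ is given in Section \ref{sdeg}.

If $Y$ is a curve and $D=\{y_1,\dots,y_n\}$, then $\Hr_\beta\big(\prod(\mu^i)_{y_i}\big)$ at $\hbar=1$ is the extended Hurwitz number of \cite{OP1}. If $N\ge2$, all points of $D$ are homologous. We then write $T_a=T_{(a)}([y])$, so that $T_\mu([y])=\prod T_{\mu_j}$. The condition $T_a$ asks for a branch through $y$ having contact of order $a$ with $D$.

\subsection{Completed cycles}

Let $\cS(z)=\frac{\sinh(z/2)}{z/2}$. For a vector $a=(a_1,\dots,a_r)$ with sum zero, define
\begin{align*}
W_1(a;z)&=\frac{\prod_j\cS(\hbar^{1/2}a_jz)}{\cS(\hbar^{1/2}z)}\,,\\
W_2(a;z)&=\int_{[0,1]^r}\exp\Big(\frac{\hbar z}2\sum_{i<j}a_ia_j\,|s_i-s_j|\,\big(1-|s_i-s_j|\big)\Big)\,ds\,,\\
W_N(a;z)&=1\qquad\text{for }N\ge3\,.
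\end{align*}
Let $\hat\mu=(\mu_1,\dots,\mu_\ell,-1,\dots,-1)$, with $d$ entries equal to $-1$. The \emph{completed $k$-cycle in dimension $N$} is the finite sum
\begin{equation}\label{cyc}
\overline{(k)}_y=(k-1)!\sum_\mu\hbar^{\ell-1}\,\frac{\prod\mu_j}{d!}\,
\Big([z^{k+1-d-\ell}]\,W_N(\hat\mu;z)\Big)\cdot(\mu)_y\,.
\end{equation}
For example, at $\hbar=1$:
$$
\begin{array}{c|c|l}
N&\overline{(2)}&\overline{(3)}\\[2pt]\hline
1&(2)&(3)+(1,1)+\frac1{12}(1)+\frac7{2880}()\rule{0pt}{14pt}\\[3pt]
2&(2)-\frac1{12}(1)&(3)+(1,1)-\frac12(2)+\frac1{120}(1)\\[3pt]
\ge3&(2)&(3)+(1,1)
\end{array}
$$

\subsection{The GW/H correspondence}

\subsubsection{}
\begin{tm}\label{T1}
Let $Y$ be a nonsingular projective variety of any dimension, let $D$ be admissible for $\beta$, and let $y_1,\dots,y_n\in D$ be distinct. Then
$$
\lang\prod_{i=1}^n\tau_{k_i}(\omega)\rang^Y_\beta
=\Hr_\beta\left(\prod_{i=1}^n\frac1{k_i!}\,\overline{(k_i+1)}_{y_i}\right).
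$$
\end{tm}

A second relative divisor, disjoint from $D$ and carrying fixed conditions, passes through the proof unchanged. With this addition, the case $N=1$ is Theorem 1 of \cite{OP1}. We use the $1$-point formula of that paper as an input.

For $N\ge2$, the rule is invertible. In particular, the Hurwitz numbers with point conditions do not depend on $D$ (Proposition \ref{inv}).

\subsubsection{}\label{ssurf}
Now let $Y$ be a surface. The genus is determined by the dimension constraint, so we set $\hbar=1$. Let $\sigma:\widetilde Y\to Y$ be the blow-up at $n$ distinct points, with exceptional curves $E_i$. Define a linear form $\Sev_\beta$ on $\Q[e_1,e_2,\dots]$ by
$$
\Sev_\beta(e_{m_1}\cdots e_{m_n})=\lang 1\rang^{\widetilde Y}_{\sigma^*\beta-\sum m_iE_i}\,,
$$
where connected components contracted by $\sigma$ are excluded. These Severi degrees count curves with multiplicity $m_i$ at the $i$th point. By \cite{GW}, they are signed and weighted counts of actual curves for a generic tame almost complex structure.

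Let $\theta=w\frac{d}{dw}$. The KdV densities $R_n(u)$ are the differential polynomials determined by $R_0=1$, by $R_n(0)=0$ for $n>0$, and by
\begin{equation}\label{len}
(2n+1)\,\theta R_{n+1}=(\theta u)\,R_n+2u\,\theta R_n-\tfrac14\theta^3R_n\,.
\end{equation}

\begin{tm}\label{T2}
Let
$$
u=\frac1w-\theta^2\log\Big(1+\sum_{m\ge1}(-w)^me_m\Big)\,.
$$
For every nonsingular projective surface $Y$ and every $\beta$,
$$
\lang\prod_{i=1}^n\tau_{k_i}(\omega)\rang^Y_\beta=\Sev_\beta\left(\prod_{i=1}^n[w^0]\,R_{k_i+2}(u)\right).
$$
The polynomials $[w^0]R_{k+2}(u)$, $k\ge0$, freely generate $\Q[e_1,e_2,\dots]$.
\end{tm}

The first substitutions are
\begin{align*}
\tau_0(\omega)&=e_1\,,\\
\tau_1(\omega)&=e_1^2-2e_2-\tfrac1{12}e_1\,,\\
\tau_2(\omega)&=\tfrac12(e_1^3-3e_1e_2+3e_3)+\tfrac12e_2+\tfrac1{240}e_1\,.
\end{align*}
For instance, in degree $1$ on $\PP^2$, the line through two points gives $\lang\tau_1(\omega)\tau_0(\omega)\rang=-\frac1{12}$ in genus $1$ and $\lang\tau_2(\omega)\tau_0(\omega)\rang=\frac1{240}$ in genus $2$.

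\subsection{Plan of the paper}

In Section \ref{S1}, the problem is reduced to Hodge integrals over spaces of relative maps to $\PP^1$. Mumford's relations leave only a few types of these. The types needed for Theorem \ref{T1} are evaluated in Section \ref{S2}. Theorem \ref{T2} is proven in Section \ref{S3}, and Theorem \ref{T3} is stated and proven in Section \ref{S4}.

\section{The geometry near a divisor}\label{S1}

\subsection{Admissible divisors}

\begin{lm}\label{adm}
Let $H$ be very ample. For $m$ large, a generic member of $|mH|$ is admissible for $\beta$.
\end{lm}

\begin{proof}
The integral curves of degree at most $H\cdot\beta$ are parameterized by a scheme of finite type, of dimension $M$ say. On each such curve, two sections of $H$ have nonconstant ratio. Their monomials of degree $m$ are independent, so containing the curve imposes at least $m+1$ conditions on $|mH|$. For $m\ge M$, a generic member contains none of these curves. By Bertini's theorem it is nonsingular, and it is connected if $N\ge2$.
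\end{proof}

\subsection{Degeneration}\label{sdeg}

Let $\mathcal Y$ be the blow-up of $Y\times\mathbb A^1$ along $D\times0$. Its special fiber is $Y\cup_DP$, where $\pi:P\to D$ is a $\PP^1$-bundle. The proper transform of $D\times\mathbb A^1$ meets the special fiber in a section $D_0\subset P$ disjoint from $Y$. The normal bundle of $D_0$ in $P$ has first Chern class
$$
\xi=c_1(N_{D/Y})\,.
$$

Fix integers $k_i\geq 0$ and even classes $\gamma_i\in H^*(D,\Q)$ for $1\le i\le n$. For $I\subset\{1,\dots,n\}$, put $\gamma_I=\prod_{i\in I}\gamma_i$. Let $\Mb_{h,I}(P/D,\mu)$ be the space of connected genus $h$ relative maps whose class is $d$ times the fiber, with markings $I$ and ordered contacts $\mu$. Each such map lies over a single point of $D$, which defines a morphism
$$
p:\Mb_{h,I}(P/D,\mu)\to D\,.
$$
Define
\begin{align}
\Gamma_{h,I,\mu}&=p_*\Big(\prod_{i\in I}\psi_i^{k_i}\ev_i^*[D_0]\cap[\Mb_{h,I}(P/D,\mu)]^{vir}\Big)\in H^*(D,\Q)\,,\notag\\
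\cc_I&=\sum_{h,\mu}\hbar^{h+\ell-1}\prod_j\mu_j\cdot\big(\mu,\gamma_I\,\Gamma_{h,I,\mu}\big)\,.\label{cI}
\end{align}
For $I=\emptyset$, the partition $\mu=\emptyset$ is omitted. The free condition in \eqref{defH} is defined, in every dimension, by
$$
\Omega=\cc_\emptyset\,.
$$

\begin{pr}\label{abs}
If $D$ is admissible for $\beta$, then
$$
\lang\prod_{i=1}^n\tau_{k_i}(\iota_*\gamma_i)\rang^Y_\beta=\Hr_\beta\Big(\sum_\Pi\prod_{I\in\Pi}\cc_I\Big)\,,
$$
where $\Pi$ runs over the set partitions of $\{1,\dots,n\}$.
\end{pr}

\begin{proof}
Extend $\iota_*\gamma_i$ to $\mathcal Y$ by pushing $\gamma_i$ forward from the proper transform of $D\times\mathbb A^1$. The extension restricts to $0$ on the component $Y$ and to $[D_0]\,\pi^*\gamma_i$ on $P$.

The degeneration formula \cite{Li} expresses the left side through pairs of relative maps to $Y$ and $P$ with matching contacts. Each node contributes its contact order and the diagonal class of $D$, and we divide by the symmetries. All markings lie over $P$. The two curve classes satisfy $\beta=\beta_Y+\pi_*\beta_P$, so admissibility gives $\pi_*\beta_P=0$ and $\beta_Y=\beta$.

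For a connected piece over $P$, the evaluation map at the contact points is $\Delta\circ p$. The piece therefore imposes the condition $T_\mu(\gamma_I\Gamma_{h,I,\mu})$ on the map to $Y$. Attaching it raises the arithmetic genus by $h+\ell-1$. The marked pieces give the factors $\cc_I$, and the unmarked pieces give $\exp\Omega$.
\end{proof}

\subsection{The obstruction bundle}

\subsubsection{}
The virtual class of $\Mb_{h,I}(P/D,\mu)$ is the fiberwise virtual class capped with $c_{top}(\EE^\vee\otimes T_D)$, where $\EE$ is the Hodge bundle \cite[Section 1.2]{MP}. Hence
\begin{equation}\label{fib}
\Gamma_{h,I,\mu}=\int_{[\Mb_{h,I}(\PP^1/\infty,\mu)]^{vir}}c_{top}(\EE^\vee\otimes T_D)\prod_{i\in I}\psi_i^{k_i}\ev_i^*[0]\ \bigg|_{t=\xi}\,.
\end{equation}
The integral is $\C^\times$-equivariant, and $t$ is the tangent weight at $0\in\PP^1$. If $x_1,\dots,x_{N-1}$ are the Chern roots of $T_D$, then
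\begin{equation}\label{eul}
c_{top}(\EE^\vee\otimes T_D)=\prod_{j=1}^{N-1}\big(x_j^h-\lambda_1x_j^{h-1}+\dots+(-1)^h\lambda_h\big)\,.
\end{equation}
We regard \eqref{eul} as a polynomial in the $\lambda$ classes with coefficients in $H^*(D,\Q)$. The next calculation is familiar from degree $0$ Gromov-Witten theory, see \cite{GeP}.

\begin{lm}\label{hodge}
Let $N\ge2$ and $h\ge1$. The part of \eqref{eul} with coefficients in $H^{2j}(D)$ vanishes for $j<N-2$. For $j=N-2$, it equals $c_{N-2}(T_D)$ times
$$
(-1)^h\lambda_h\ \ (N=2)\,,\qquad-\lambda_h\lambda_{h-1}\ \ (N=3)\,,\qquad-\delta_{h,1}\lambda_1\ \ (N\ge4)\,.
$$
\end{lm}

\begin{proof}
Mumford's relation $c(\EE)c(\EE^\vee)=1$ gives $\lambda_h^2=0$, and $\lambda_{h-1}^2=2\lambda_h\lambda_{h-2}$ for $h\ge2$. A monomial which omits two of the roots therefore has coefficient $0$. The only other monomials of degree at most $N-2$ are the products of $N-2$ distinct roots. Each has coefficient $(-1)^h\lambda_h\big((-1)^{h-1}\lambda_{h-1}\big)^{N-2}$.
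\end{proof}

\subsubsection{}
We can now justify the formula for $\Omega$ in \eqref{defH}.

\begin{lm}\label{free}
If $N\ne4$, then $\Omega=T_{(1)}(1)$. If $N=4$, all other terms of $\Omega$ have $h\ge3$.
\end{lm}

\begin{proof}
The class $\Gamma_{h,\emptyset,\mu}$ has complex degree
$$
j=(N-3)h+2-d-\ell\le(N-3)h\,.
$$
For $h=0$, only $\mu=(1)$ is possible, and the class is $1$.

Let $h\ge1$. If $N\le2$, then $j<0$. If $N=3$, or if $N\ge4$ and $h=1$, then $j<N-2$ and Lemma \ref{hodge} applies. If $N=4$ and $h=2$, then $j\le N-2$ and the same Lemma applies. Finally, let $N\ge5$ and $h\ge2$. The class \eqref{eul} is pulled back from $\Mb_h\times D$, and its degree $(N-1)h$ exceeds the dimension $3h-3+N-1$.
\end{proof}

\subsection{Double ramification cycles}

Let $\DR_h(0,a)$ be the double ramification cycle with multiplicities $a$ and one further marking of multiplicity $0$. The cotangent class at the further marking is denoted $\psi_0$.

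\begin{lm}\label{dr}
Let $\mu\ne\emptyset$. Let $\alpha=\lambda_h$ with $h\geq0$, or $\alpha=\lambda_h\lambda_{h-1}$ with $h\geq 1$. Then, non-equivariantly,
$$
\int_{[\Mb_{h,1}(\PP^1/\infty,\mu)]^{vir}}\alpha\,\psi_1^k\ev_1^*[0]=\frac1{d!}\int_{\DR_h(0,\hat\mu)}\alpha\,\psi_0^k\,.
$$
\end{lm}

\begin{proof}
Degenerate $\PP^1$ to two components, the first of which carries both $\infty$ and the point condition. The class $\lambda_h$ vanishes unless the pieces of the domain are glued along a tree. On a tree, it is the product of the top $\lambda$ classes of the pieces. The class $\lambda_h\lambda_{h-1}$ vanishes unless, in addition, one piece has genus $h$.

Consider a piece of genus $h'$ and profile $\nu$ over the second component. Its virtual dimension is $2h'-2+|\nu|+\ell(\nu)\ge2h'$. Its integrand has degree $0$ if $h'=0$, and degree less than $2h'$ otherwise. Hence $h'=0$ and $\nu=(1)$. There are $d$ such pieces, which gives the factor $1/d!$. The curve over the first component is then connected of genus $h$.

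By the rigidification lemma \cite[Lemma 2]{MP}, the virtual class over the first component, capped with the point condition, pushes forward to the rubber virtual class. The passage to rubber maps, and then to stable curves, contracts only rational components with two special points, neither of which is the interior marking. The classes $\alpha$ and $\psi_1$ are therefore pulled back from the moduli space of curves.
\end{proof}

For $\mu=\emptyset$ and $h\ge1$, the left side vanishes, since the degree $0$ virtual class supplies another factor of $\lambda_h$.

\section{The completion coefficients}\label{S2}

\subsection{The KdV hierarchy}\label{skdv}

\subsubsection{}
Let $u=\sum_{a\ne0}u_aw^a$ and $w=e^{ix}$, so that $\partial_x=i\theta$. We write $\int dx$ for the coefficient of $w^0$. Define
$$
g_k=\sum_{h\ge0,\,r\ge2}\frac{(-\eta)^h}{r!}\sum_{a_1+\dots+a_r=0}u_{a_1}\cdots u_{a_r}\int_{\DR_h(0,a)}\psi_0^k\,\lambda_h\sum_{j=0}^h\epsilon^j\lambda_j\,.
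$$
We use three results of Buryak \cite[Section 3]{Bu}.
\begin{enumerate}
\item[(i)] The coefficient of $\eta^h$ in $g_k$ is the integral of a differential polynomial with $2h$ derivatives. For $h=0$, it is $\int\frac{u^{k+2}}{(k+2)!}dx$. The $g_k$ commute under the bracket $\{f,g\}=\int\frac{\delta f}{\delta u}\,\partial_x\frac{\delta g}{\delta u}\,dx$.
\item[(ii)] In terms of the Bernoulli numbers $B_{2h}$,
$$
g_1=\int\Big(\frac{u^3}6+\sum_{h\ge1}\eta^h\epsilon^{h-1}\frac{|B_{2h}|}{2\,(2h)!}\,u\,\partial_x^{2h}u\Big)dx\,.
$$
\item[(iii)] At $\epsilon=0$ and $\eta=1$, the $g_k$ are the KdV Hamiltonians: $g_k=\int R_{k+2}(u)\,dx$.
\end{enumerate}

\subsubsection{}
\begin{lm}\label{heat}
For nonzero integers $a_1,\dots,a_r$ with sum zero and $r\geq2$,
$$
\sum_{h\ge0}(-\hbar z)^h\int_{\DR_h(0,a)}\lambda_h\,\psi_0^{h+r-2}=W_2(a;z)\,.
$$
\end{lm}

\begin{proof}
In the variable $x$, equation \eqref{len} is the Lenard recursion for the heat coefficients of the operator $\frac12\partial_x^2+u$, see \cite{MM}. That is, $\sum z^nR_n$ is the expansion at $z=0$ of $\sqrt{2\pi z}$ times the diagonal of the heat kernel at time $z$. Let $u$ be a trigonometric polynomial. The Feynman-Kac formula gives
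$$
\sum_{n\ge0}z^nR_n(u)=\mathbf E\,\exp\Big(z\int_0^1u(x+\sqrt z\,b_s)\,ds\Big)\,,
$$
where $b_s$ is the standard Brownian bridge.

The increment $b_s-b_{s'}$ has variance $|s-s'|(1-|s-s'|)$. Since $\sum a_j=0$, the Gaussian variable $\sum a_jb_{s_j}$ has variance
$$
-\sum_{i<j}a_ia_j\,|s_i-s_j|\,(1-|s_i-s_j|)\,.
$$
Expanding the exponential and taking the constant term, we obtain
\begin{equation}\label{RW}
\sum_{n\ge0}z^n\,[w^0]R_n(u)=\sum_{r\ge0}\frac{z^r}{r!}\sum_{a_1+\dots+a_r=0}u_{a_1}\cdots u_{a_r}\,W_2(a;z)\big|_{\hbar=1}\,.
\end{equation}
Now compare with (iii). The integral $\int_{\DR_h(0,a)}\lambda_h\psi_0^k$ vanishes unless $k+2=h+r$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Apply Proposition \ref{abs} with $\gamma_i=[y_i]$, so that $\iota_*\gamma_i=\omega$. Since $[y_i][y_j]=0$ for $i\ne j$, only the partition into singletons contributes. Multiplication by $[y_i]$ kills $\xi$ and the Chern classes of $T_D$ in \eqref{fib}. Therefore,
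$$
\cc_{\{i\}}=\sum_{h,\mu}\hbar^{h+\ell-1}\prod_j\mu_j\cdot I^N_h(k_i,\mu)\cdot(\mu)_{y_i}\,,
$$
where
$$
I^N_h(k,\mu)=\int_{[\Mb_{h,1}(\PP^1/\infty,\mu)]^{vir}}\big((-1)^h\lambda_h\big)^{N-1}\psi_1^k\ev_1^*[0]
$$
is a non-equivariant integral. By \eqref{cyc}, we must show
\begin{equation}\label{goal}
\sum_{h}\hbar^hI^N_h(k,\mu)=\frac1{d!}\,[z^{k+2-d-\ell}]\,W_N(\hat\mu;z)\,.
\end{equation}

For $N=1$, equation \eqref{goal} is Theorem 2 of \cite{OP1} with $\nu=(1^d)$.

For $N\ge3$, all terms with $h>0$ vanish because $\lambda_h^2=0$. The term $h=0$ does not depend on $N$. By the case $N=1$, it equals $\delta_{k+2,d+\ell}/d!$, as required.

For $N=2$, equation \eqref{goal} follows from Lemmas \ref{dr} and \ref{heat} if $\mu\ne\emptyset$. Both sides vanish if $\mu=\emptyset$. \qed

\subsection{Inversion}

\begin{pr}\label{inv}
Let $N\ge2$ and $\mathsf t_k=\frac1{k!}\overline{(k+1)}$. The elements $\mathsf t_0,\mathsf t_1,\dots$ freely generate $\Q[\hbar][T_1,T_2,\dots]$ over $\Q[\hbar]$. The numbers $\Hr_\beta(T_{a_1}\cdots T_{a_n})$ are independent of the admissible divisor $D$. For $N\ge3$,
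$$
T_a=-\frac1{\hbar a^2}\,[z^{a+1}]\exp\Big(-a\hbar\sum_{k\ge0}(k+1)!\,\mathsf t_k\,z^{k+2}\Big)\,.
$$
\end{pr}

\begin{proof}
By \eqref{cyc}, the difference $k!\,\mathsf t_k-T_{k+1}$ lies in $\Q[\hbar][T_1,\dots,T_k]$. The first claim follows. The second then follows from Theorem \ref{T1}, whose left side does not involve $D$.

For $N\ge3$, let $u=w^{-1}+\hbar\sum_{a>0}aT_aw^a$. Formula \eqref{cyc} says
$$
\hbar\,\mathsf t_k=[w^0]\frac{u^{k+2}}{(k+2)!}\,.
$$
Use $z=1/u$ as a formal coordinate in place of $w$. For $n\ge1$, we have $n\,[z^n]\log(w/z)=\operatorname{Res}z^{-n}\frac{dw}w=[w^0]u^n$. Hence
$$
w=z\exp\Big(\hbar\sum_{k\ge0}(k+1)!\,\mathsf t_k\,z^{k+2}\Big)\,.
$$
Finally, $\hbar aT_a=\operatorname{Res}u\,w^{-a-1}dw=-\frac1a\operatorname{Res}w^{-a}z^{-2}dz$.
\end{proof}

\section{The Gromov-Witten theory of surfaces}\label{S3}

\subsection{Multiple points}

Let $N=2$ and $\hbar=1$. Identify $\Q[e_1,e_2,\dots]$ with $\Q[T_1,T_2,\dots]$ by
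\begin{equation}\label{newton}
\Theta(w)=1+\sum_{m\ge1}(-w)^me_m=\exp\Big(-\sum_{a\ge1}\frac{T_a}a\,w^a\Big)\,.
\end{equation}
Thus the $e_m$ and the $T_a$ are related as the elementary symmetric functions and the power sums.

\begin{pr}\label{sev}
Under \eqref{newton}, we have $\Sev_\beta=\Hr_\beta$.
\end{pr}

\begin{proof}
By deformation invariance, the blown-up points may be taken to be $y_1,\dots,y_n\in D$. Blow up $\mathcal Y$ along the proper transforms of the sections $y_i\times\mathbb A^1$. The result is a degeneration of $\widetilde Y$ to $Y\cup_D\widetilde P$, where $\widetilde P$ is the blow-up of $P$ at the points $y_i\in D_0$.

We repeat the proof of Proposition \ref{abs}. By admissibility, every connected piece over $\widetilde P$ lies over a single point of $D$. Let $f$ be the fiber class. The fiber over $y_i$ has two components, of classes $f-E_i$ and $E_i$, and only the first meets $D$. A piece therefore has class
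$$
df-mE_i\,,\qquad m\le d\,.
$$
The pieces with $d=0$ are the components contracted by $\sigma$, which are excluded. So $d\ge\ell\ge1$. In genus $h$, the virtual dimension is
$$
(d-m)+(\ell-1)+h\,.
$$

If $m=0$, the dimension is at least $1$. The push-forward to the curve $D$ then vanishes unless $d=1$ and $h=0$. In that case it is the fundamental class, as is seen over a generic point. These pieces contribute $T_{(1)}(1)$.

If $m\ne0$, the push-forward is supported at $y_i$, so the dimension must be $0$. Then $m=d$, $\ell=1$, and $h=0$. The piece is a genus $0$ cover of the $(-1)$-curve of class $f-E_i$, fully ramified over $D$. Its invariant is $(-1)^{d-1}/d^2$, see \cite{BP} and \cite[Section 5]{GPS}. With the gluing factor $d$, it contributes $(-1)^{d-1}T_d/d$.

Weight the class $\sigma^*\beta-\sum m_iE_i$ by $\prod(-w_i)^{m_i}$ and sum over the $m_i$. The degeneration formula gives
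$$
\lang\exp\Big(T_{(1)}(1)-\sum_{i=1}^n\sum_{d\ge1}\frac{T_d}d\,w_i^d\Big)\rang^{Y/D}_\beta=\Hr_\beta\Big(\prod_{i=1}^n\Theta(w_i)\Big)\,.
$$
The Proposition follows by taking coefficients.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

By \eqref{newton}, the potential in Theorem \ref{T2} is
$$
u=w^{-1}+\sum_{a\ge1}aT_aw^a\,.
$$
For this potential, the vectors occurring in \eqref{RW} are the permutations of the vectors $\hat\mu$. Each $\hat\mu$ has $r!/(d!\,|\Aut(\mu)|)$ permutations, where $r=d+\ell$. Comparison with \eqref{cyc} gives
$$
[w^0]\,R_{k+2}(u)=\frac1{k!}\,\overline{(k+1)}\,.
$$
Theorem \ref{T2} now follows from Theorem \ref{T1} and Propositions \ref{inv} and \ref{sev}. \qed

\section{Beyond the stationary sector}\label{S4}

\subsection{The substitution rule}

\subsubsection{}
Let $N\ge3$. When the cycles representing the $\gamma_i$ have positive dimension, they may meet each other, and they detect the Chern classes of $N_{D/Y}$ and $T_D$. Two new families of coefficients are needed.

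For $\kappa\in\Z$, let $(1+s)_\kappa=\Gamma(1+s+\kappa)/\Gamma(1+s)$. An \emph{$(I,\mu)$-tree} is a tree with vertex set $I$, with a positive integer weight $a_e$ on each edge, and with $\ell$ labeled legs of weights $\mu_1,\dots,\mu_\ell$. Let $v_i$ be the number of edges and legs at the vertex $i$. Let $\kappa_i$ be the sum of their weights, where an edge joining $i$ to a smaller vertex is counted with a minus sign. Define
\begin{equation}\label{G}
G_{I,\mu}(t)=\sum_{(I,\mu)\text{-trees}}\ \prod_ea_e\prod_{i\in I}\,[z^{k_i}]\,\frac{z^{\kappa_i+v_i-2}}{(1+tz)_{\kappa_i}}\,.
\end{equation}
The sum is finite. Indeed, a nonzero term has $\kappa_i\le k_i+2$ and $\sum\kappa_i=d$, and on a given tree the $\kappa_i$ determine the edge weights. For a single vertex,
$$
G_{\{i\},\mu}(t)=[z^{k_i+2-d-\ell}]\,\frac1{(1+tz)(2+tz)\cdots(d+tz)}\,.
$$

For $h\ge1$ and $a=(a_1,\dots,a_r)$, define
\begin{equation}\label{J}
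J_h(a)=\frac{|B_{2h}|}{2\,(2h)!}\sum_{A}\frac{(|A|-1)!\,(r-|A|-1)!}{(r-1)!}\Big(\sum_{j\in A}a_j\Big)^{2h},
\end{equation}
where $A$ runs over the nonempty proper subsets of $\{1,\dots,r\}$. Let
$$
Q_k=\sum_h\ \sum_{d+\ell=k+1}\hbar^{h+\ell-1}\,\frac{\prod\mu_j}{d!}\,J_h(\hat\mu)\cdot(\mu)_y\,.
$$
The outer sum is over all $h\ge1$ if $N=3$, and over $h=1$ only if $N\ge4$.

\subsubsection{}
\begin{tm}\label{T3}
Let $N\ge3$, let $D$ be admissible for $\beta$, and let $\gamma_1,\dots,\gamma_n\in H^*(D,\Q)$ have positive even degrees. Then
$$
\lang\prod_{i=1}^n\tau_{k_i}(\iota_*\gamma_i)\rang^Y_\beta=\Hr_\beta\Big(\sum_\Pi\prod_{I\in\Pi}\cc_I\Big)\,,
$$
where
$$
\cc_I=\sum_\mu\hbar^{\ell-1}\prod_j\mu_j\cdot\big(\mu,\gamma_I\,G_{I,\mu}(\xi)\big)-
\begin{cases}
\big(\int_D\gamma_i\,c_{N-2}(T_D)\big)\,Q_{k_i}\,,&I=\{i\}\,,\\
0\,,&|I|>1\,.
\end{cases}
$$
\end{tm}

For $D$ as in Lemma \ref{adm}, the hard Lefschetz theorem shows that the classes $\iota_*\gamma$ include all even classes of $Y$ of real degree greater than $N$.

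As an example, let $N=3$ and $\gamma\in H^2(D)$. A single insertion $\tau_1(\iota_*\gamma)$ is replaced by
$$
T_{(2)}(\gamma)-T_{(1)}(\gamma\xi)-\Big(\int_D\gamma\,c_1(T_D)\Big)\sum_{h\ge1}\frac{|B_{2h}|}{(2h)!}\,\hbar^h\,T_1\,.
$$

\subsection{Genus 0}

\begin{lm}\label{trees}
For $I\ne\emptyset$, we have the equivariant evaluation
$$
\int_{[\Mb_{0,I}(\PP^1/\infty,\mu)]^{vir}}\prod_{i\in I}\psi_i^{k_i}\ev_i^*[0]=G_{I,\mu}(t)\,.
$$
\end{lm}

\begin{proof}
Let $I=\{1,\dots,m\}$. We use the operator formula for the equivariant theory of $\PP^1$ relative to $\infty$ \cite[Section 3]{OP2}. It states that the corresponding disconnected invariant, summed over all genera, is the coefficient of $\prod z_i^{k_i+1}$ in the vacuum expectation
$$
\frac1{\prod\mu_j}\lang\mathsf A(z_1)\cdots\mathsf A(z_m)\,e^{\alpha_1}\prod_j\alpha_{-\mu_j}\rang,
$$
where
$$
\mathsf A(z)=\cS(z)^{tz}\sum_{\kappa\in\Z}\frac{(z\,\cS(z))^\kappa}{(1+tz)_\kappa}\,\mathcal E_\kappa(z)\,.
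$$
Here $[\alpha_a,\alpha_b]=a\,\delta_{a+b,0}$. By the boson-fermion correspondence, the operators $\mathcal E_\kappa$ of \cite{OP1} are
$$
\mathcal E_\kappa(z)=\sum_{v\ge0}\frac{z^{v-1}}{v!}\sum_{\substack{a_1+\dots+a_v=\kappa\\a_j\ne0}}\frac{\prod\cS(a_jz)}{\cS(z)}:\!\alpha_{a_1}\cdots\alpha_{a_v}\!:\,.
$$

Wick's theorem writes the expectation as a sum over graphs with vertex set $I$. An edge of weight $a$ between $i<j$ pairs $\alpha_a$ at $i$ with $\alpha_{-a}$ at $j$, and contributes $a$. The pairings with the $\alpha_{-\mu_j}$ are the legs, and they cancel the prefactor. The operator $e^{\alpha_1}$ pairs only with the $\alpha_{-\mu_j}$, and accounts for the unmarked components. The connected invariants are thus given by the connected graphs, with vertex weights
$$
\frac{z_i^{\kappa_i+v_i-1}}{(1+tz_i)_{\kappa_i}}\cdot\cS(z_i)^{tz_i+\kappa_i-1}\prod\cS(a_jz_i)\,.
$$

Set $\deg z_i=1$ and $\deg t=-1$. By the dimension constraint, the connected genus $h$ invariants form the part of degree $2h-2+d+\ell+m$. A connected graph with first Betti number $b$ has lowest degree $2b-2+d+\ell+m$, and the nonconstant terms of the $\cS$-factors raise the degree. Hence genus $0$ is obtained by keeping the trees and replacing $\cS$ by $1$. This is \eqref{G}.
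\end{proof}

\subsection{The $\lambda_h\lambda_{h-1}$ integrals}

\begin{lm}\label{lamlam}
For $h\ge1$, $r\geq 2$, and nonzero integers $a_1,\dots,a_r$ with sum zero,
$$
\int_{\DR_h(0,a)}\lambda_h\lambda_{h-1}\,\psi_0^{r-1}=J_h(a)\,.
$$
\end{lm}

\begin{proof}
Let $f_k$ be the coefficient of $(-\eta)^h\epsilon^{h-1}$ in $g_k$. By (ii) of Section \ref{skdv},
$$
f_1=\frac12\int u\,Lu\,dx\,,\qquad L=\frac{|B_{2h}|}{(2h)!}\,\theta^{2h}\,.
$$
The square of the top $\lambda$ class vanishes in positive genus. So in every term of $g_k$ of positive genus, the exponent of $\eta$ exceeds that of $\epsilon$. The coefficient of $(-\eta)^h\epsilon^{h-1}$ in $\{g_k,g_1\}=0$ is therefore
\begin{equation}\label{lin}
\Big\{f_k,\int\frac{u^3}6dx\Big\}+\Big\{\int\frac{u^{k+2}}{(k+2)!}dx,\,f_1\Big\}=0\,.
\end{equation}
The first bracket is the derivative of $f_k$ along the flow $\partial_su=u\,\partial_xu$.

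We first show that \eqref{lin} has at most one solution with $2h$ derivatives. The difference of two solutions is conserved by the flow. Its variational derivative $V$ is then annihilated by the derivation $\mathcal D=\partial_s-u\,\partial_x$. Write $u^{(m)}=\partial_x^mu$. We have $\mathcal Du=0$ and $\mathcal Du'=(u')^2$, while for $m\ge2$,
$$
\mathcal Du^{(m)}=(m+1)\,u'u^{(m)}+(\text{terms in }u'',\dots,u^{(m-1)})\,.
$$
Order the monomials in $u',u'',\dots$ lexicographically, with higher derivatives first. If $V\ne0$, the leading term of $\mathcal DV$ is a positive multiple of $u'$ times the leading term of $V$. Hence $V=0$.

We now exhibit a solution. Let $\Phi(z)=(e^{zu}-1)/z$. Along the flow, $\partial_s\Phi=\partial_x\partial_z\Phi$. The function
$$
K(z_1,z_2)=\int\partial_x\Phi(z_1)\cdot L\Phi(z_2)\,dx
$$
is antisymmetric, and
$$
\partial_s\int\Phi(z_1)\,L\Phi(z_2)\,dx=(\partial_{z_1}-\partial_{z_2})K(z_1,z_2)\,.
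$$
It follows that the series
$$
f(z)=\frac{z^2}2\int_0^zd\zeta\int\Phi(\zeta)\,L\Phi(z-\zeta)\,dx
$$
satisfies $\partial_sf(z)=z^2K(z,0)$. On the other hand,
$$
\Big\{\int e^{zu}dx,\,f_1\Big\}=z\int e^{zu}\,\partial_xLu\,dx=-z^2K(z,0)\,.
$$
By uniqueness, $f_k=[z^{k+2}]f(z)$. Euler's beta integral now gives
$$
f_{r-1}=\frac12\sum_{m=1}^{r-1}\frac{(m-1)!\,(r-m-1)!}{(r-1)!}\int\frac{u^m}{m!}\,L\Big(\frac{u^{r-m}}{(r-m)!}\Big)dx\,.
$$
Its symmetrized coefficient of $u_{a_1}\cdots u_{a_r}/r!$ is \eqref{J}.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

By Proposition \ref{abs}, it remains to evaluate \eqref{cI}. The terms with $h=0$ are given by \eqref{fib} and Lemma \ref{trees}.

Let $h\ge1$. By Lemma \ref{hodge}, the class $\Gamma_{h,I,\mu}$ has complex degree at least $N-2=\dim D-1$. So $\gamma_I\Gamma_{h,I,\mu}$ vanishes unless $\gamma_I\in H^2(D)$, which forces $I=\{i\}$. In that case, the product $\gamma_i\,c_{N-2}(T_D)$ already has top degree, and we may set $t=0$ in \eqref{fib}. We obtain
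$$
\gamma_i\,\Gamma_{h,\{i\},\mu}=-\Big(\int_D\gamma_i\,c_{N-2}(T_D)\Big)\,[y]\int_{[\Mb_{h,1}(\PP^1/\infty,\mu)]^{vir}}\lambda_h\lambda_{h-1}\,\psi_1^{k_i}\ev_1^*[0]
$$
if $N=3$ or $h=1$, and zero otherwise.

The last integral vanishes unless $\mu\ne\emptyset$ and $k_i=d+\ell-1$. It then equals $J_h(\hat\mu)/d!$ by Lemmas \ref{dr} and \ref{lamlam}. Summing over $h$ and $\mu$ produces the term containing $Q_{k_i}$. \qed

\begin{thebibliography}{99}

\bibitem{BP} J.~Bryan and R.~Pandharipande, \emph{Curves in Calabi-Yau threefolds and topological quantum field theory}, Duke Math. J. 126 (2005).

\bibitem{Bu} A.~Buryak, \emph{Double ramification cycles and integrable hierarchies}, Comm. Math. Phys. 336 (2015), arXiv:1403.1719. The section cited is the one entitled ``Main construction''.

\bibitem{Ga1} A.~Gathmann, \emph{Absolute and relative Gromov-Witten invariants of very ample hypersurfaces}, Duke Math. J. 115 (2002).

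\bibitem{Ga2} A.~Gathmann, \emph{Gromov-Witten invariants of blow-ups}, J. Algebraic Geom. 10 (2001).

\bibitem{GW} C.~Gerig and C.~Wendl, \emph{Generic transversality for unbranched covers of closed pseudoholomorphic curves}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{GeP} E.~Getzler and R.~Pandharipande, \emph{Virasoro constraints and the Chern classes of the Hodge bundle}, Nuclear Phys. B 530 (1998).

\bibitem{GKP} T.~Graber, J.~Kock, and R.~Pandharipande, \emph{Descendant invariants and characteristic numbers}, Amer. J. Math. 124 (2002).

\bibitem{GPS} M.~Gross, R.~Pandharipande, and B.~Siebert, \emph{The tropical vertex}, Duke Math. J. 153 (2010).

\bibitem{Hu} J.~Hu, \emph{Gromov-Witten invariants of blow-ups along points and curves}, Math. Z. 233 (2000).

\bibitem{HLR} J.~Hu, T.-J.~Li, and Y.~Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

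\bibitem{JY} F.~Janda and T.~Y.~Yu, \emph{Gromov-Witten invariants with naive tangency conditions}, arXiv:2310.13059.

\bibitem{Li} J.~Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).

\bibitem{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov-Witten theory}, Topology 45 (2006).

\bibitem{McS} D.~McDuff and K.~Siegel, \emph{Counting curves with local tangency constraints}, J. Topol. 14 (2021).

\bibitem{MM} H.~McKean and P.~van Moerbeke, \emph{The spectrum of Hill's equation}, Invent. Math. 30 (1975).

\bibitem{MiS} G.~Mikhalkin and K.~Siegel, \emph{Ellipsoidal superpotentials and stationary descendants}, arXiv:2307.13252.

\bibitem{OP1} A.~Okounkov and R.~Pandharipande, \emph{Gromov-Witten theory, Hurwitz theory, and completed cycles}, Ann. of Math. 163 (2006).

\bibitem{OP2} A.~Okounkov and R.~Pandharipande, \emph{Virasoro constraints for target curves}, Invent. Math. 163 (2006).

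\end{thebibliography}

\end{document}
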